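\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\bG}{\mathbf G}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\MI}{\operatorname{MI}}

\title{All transitions in the density version of the\\ Erd\H os--Hajnal Ramsey problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1972, Erd\H os and Hajnal asked how many vertices force a red/blue coloring
of a complete $k$-uniform hypergraph to contain $e$ red edges on $s$ vertices or
a blue clique of size $t$. They predicted that the growth rate in $t$ passes
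through $k-2$ sharp transitions as $e$ increases. We solve this problem for all
$k$, $s$ and $e$ when the blue clique may contain a small constant fraction
$\alpha$ of red edges. There are again $k-2$ transitions, but no towers: the
growth rates are $\Theta(t),2^{\Theta(t)},2^{\Theta(t^2)},\dots,2^{\Theta(t^{k-2})}$,
and each threshold is given by an explicit extremal problem on $s$ vertices.
More generally, for any family of forbidden red hypergraphs, we show that as
$\alpha$ varies in $(0,1)$ the growth rate changes exactly at the uniform
Tur\'an densities of the family, and we determine it at every other $\alpha$.
We also obtain an optimal hypergraph analogue of R\"odl's theorem on almost
homogeneous sets. The case $\alpha=0$ remains open.
\end{abstract}

\section{Introduction}

Write $r_k(s,t)$ for the number of vertices needed to force a red $s$-clique or
a blue $t$-clique in a two-coloring of a complete $k$-uniform hypergraph
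($k$-graph). For fixed $s>k\ge3$, its growth in $t$ is poorly understood. In the
first case, the known bounds are
$2^{\Omega(t\log t)}\le r_3(4,t)\le 2^{O(t^2\log t)}$ \cite{CFS10}, and the
tower height of $r_4(5,t)$ was found only this year \cite{DHLW}.

To see where this growth comes from, Erd\H os and Hajnal \cite{EH72} studied the
number $r_k(s,e;t)$, in which the red clique is replaced by any $e$ red edges on
$s$ vertices. They conjectured that as $e$ increases, the growth passes from
polynomial to exponential, then to doubly exponential, and so on, through $k-2$
transitions. The first comes just after $e=g_k(s)$, the largest number of edges
in an $s$-vertex iterated blowup of an edge. This was shown by Conlon, Fox, and
Sudakov \cite{CFS10} for $k=3$ and special $s$, by Mubayi and Razborov \cite{MR}
for $k\ge4$, and by Ascoli, He, and Yu \cite{AHY} in the remaining cases.
Gishboliner, Hajebi, and Li \cite{GHL} have since characterized the individual
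$3$-graphs with polynomial growth. The later transitions are largely understood
for $s=k+1$ \cite{MS}. For general $s$, locating the second one is posed as a
problem in \cite{AHY}.

Erd\H os \cite{Erd90} also considered a density form of Ramsey's problem. He
asked for the largest set guaranteed among $N$ vertices in which one of the two
colors has density at most $\alpha$, and whether the answer jumps as $\alpha$
varies. It has order $(\log N)^{1/(k-1)}$ for every $0<\alpha<1/2$, by results
of Conlon, Fox, and Sudakov \cite{CFS11} for $k=3$ and, very recently, of Mubayi
\cite{Mub} for all $k$. In this paper we solve the corresponding form of the
Erd\H os--Hajnal problem.

We identify a coloring with its red $k$-graph. The \emph{density} of a vertex
set is the fraction of its $k$-subsets that are edges. Throughout, $k\ge3$, and
$\cH$ is a nonempty family of $k$-graphs, each with at least one edge. Implied
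constants may depend on everything except $t$ and $N$.

\begin{definition}
Let $r(\cH;t,\alpha)$ be the least $N$ such that every $\cH$-free $k$-graph on
$N$ vertices has a set of $t$ vertices with density at most $\alpha$. We write
$r_k(s,e;t,\alpha)$ when $\cH$ consists of all $k$-graphs with $s$ vertices and
$e$ edges, so that $r_k(s,e;t,0)=r_k(s,e;t)$.
\end{definition}

Mubayi's work gives $r(\cH;t,\alpha)\le2^{O(t^{k-1})}$ for every $\cH$ and every
$\alpha>0$. We will see that this is never tight. The true exponent is governed
by the following notion, in which the \emph{position} of a vertex in an edge is
its rank among the vertices of that edge.

\begin{definition}
A $k$-graph is \emph{$j$-consistent} if its vertices can be ordered so that
whenever two edges share more than $j$ vertices, each shared vertex has the same
position in both. Let $g_{k,j}(s)$ be the largest number of edges in a
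$j$-consistent $k$-graph on $s$ vertices.
\end{definition}

Up to a shift of index, these are the vanishing orders of \cite{RRSvan,ADLY}.
Every $k$-graph is $(k-1)$-consistent, so $g_{k,k-1}(s)=\binom sk$. Put
$c_k=\prod_{i=2}^{k-1}\binom ki^{-\binom ki}$.

\begin{thm}\label{thm:EH}
Let $s>k\ge3$ and $0<\alpha<c_k$. Then
\[
r_k(s,e;t,\alpha)=
\begin{cases}
\Theta(t)&\text{if }1\le e\le g_{k,1}(s),\\
2^{\Theta(t^j)}&\text{if }g_{k,j}(s)<e\le g_{k,j+1}(s),\quad 1\le j\le k-2.
\end{cases}
\]
If $s$ is large in terms of $k$, then all $k-1$ ranges of $e$ are nonempty.
\end{thm}

For $k\ge4$, the theorem of Mubayi and Razborov \cite{MR} on rainbow tournaments
gives $g_{k,1}(s)=g_k(s)$. So the first transition is in the same place as in
the original problem. After it, the two problems behave very differently. For
example, $r_k(k+1,t)$ is a tower of height $k-1$ in a power of $t$ \cite{DHLW},
but allowing any small fixed $\alpha>0$ reduces it to $2^{\Theta(t^{k-2})}$.

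Theorem~\ref{thm:EH} comes from a result that covers every family and also
answers the analogue of Erd\H os's question about jumps. To state it, we recall
the uniform Tur\'an densities, in the partite form used by Reiher, R\"odl, and
Schacht \cite{RRSman}.

\begin{definition}
A \emph{$j$-cylinder} in $V_1\times\dots\times V_M$ is a set
$\bigcap_{S\in\binom{[M]}j}Q_S$, where membership in $Q_S$ depends only on the
coordinates in $S$. A $k$-graph on an $N$-set $V$ is \emph{$(d,\eta,j)$-dense} if
in every $j$-cylinder $Q\subseteq V^k$, at least $d|Q|-\eta N^k$ tuples form
edges. The \emph{uniform Tur\'an density} $\pi_j(\cH)$ is the supremum of those
$d$ such that, for every $\eta>0$, there are arbitrarily large $\cH$-free
$(d,\eta,j)$-dense $k$-graphs.
\end{definition}

These numbers satisfy $\pi_1(\cH)\ge\dots\ge\pi_{k-1}(\cH)=0$. Our main theorem
is the following.

\begin{thm}\label{thm:main}
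For every family $\cH$ of $k$-graphs and every $0<\alpha<1$,
\[
r(\cH;t,\alpha)=
\begin{cases}
\Theta(t)&\text{if }\alpha>\pi_1(\cH),\\
2^{\Theta(t^j)}&\text{if }\pi_{j+1}(\cH)<\alpha<\pi_j(\cH),\quad 1\le j\le k-2.
\end{cases}
\]
\end{thm}

For instance, the $3$-graph with four vertices and three edges has $\pi_1=1/4$
\cite{GKV}. Hence $r_3(4,3;t,\alpha)$ is linear for $\alpha>1/4$ and is
$2^{\Theta(t)}$ for $0<\alpha<1/4$. At $\alpha=0$ it is $2^{\Theta(t\log t)}$
\cite{EH72,FH}.

The method also handles forbidden induced subgraphs. A class of $k$-graphs is
\emph{hereditary} if it is closed under isomorphism and under taking induced
subgraphs. Call a set \emph{$\varepsilon$-homogeneous} if its density is at most
$\varepsilon$ or at least $1-\varepsilon$. R\"odl \cite{Rodl} proved that graphs
in a proper hereditary class have $\varepsilon$-homogeneous sets of linear size.
This fails for hypergraphs, and we determine what replaces it. Put
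\[
L_1(N)=N,\qquad L_j(N)=(\log N)^{1/(j-1)}\quad\text{for }j\ge2.
\]

\begin{thm}\label{thm:rodl}
Let $\cP$ be a hereditary class of $k$-graphs that has arbitrarily large members
and omits some $k$-graph. There is $j\in\{1,\dots,k-1\}$ such that, for all
sufficiently small $\varepsilon>0$, the largest $\varepsilon$-homogeneous set
guaranteed in an $N$-vertex member of $\cP$ has size $\Theta(L_j(N))$. In
particular, this size is always $\Omega((\log N)^{1/(k-2)})$, and that bound is
tight for the class with no clique on $k+1$ vertices.
\end{thm}

Three earlier results are especially close to our arguments.
Lemma~\ref{lem:box} is a weighted form of Mubayi's blowup theorem \cite{Mub},
which extends a theorem of Nikiforov \cite{Nik} to hypergraphs. For $k=3$ and a
single forbidden $3$-graph, the lower bound in Theorem~\ref{thm:main} follows
from Lamaison's palette theorem \cite{Lam}. The link between consistent orders
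and $\pi_j=0$ was proved for $k=3$ by Reiher, R\"odl, and Schacht \cite{RRSvan}.
We prove the versions we need in full.

\section{Proof Outline}

Everything rests on one dichotomy: either a hereditary class supports a random
construction with a prescribed amount of independence, or all of its members
have large sets of atypical density. In this section we state the dichotomy,
deduce the main theorems, and prove the lower bounds. Sections~\ref{sec:box} and
\ref{sec:models} prove the dichotomy, and Section~\ref{sec:consistent} decides
when the random constructions exist.

\subsection{Reduction to a dichotomy}

Fix $1\le j\le k-1$. For a $k$-graph $G$ and a vertex set $U$, let $G[U]$ be the
induced subgraph, and let $G^U$ be the set of edges that meet $U$ in at most $j$
vertices.

\begin{definition}
A random $k$-graph $\bG$ on $\NN$ is \emph{spreadable} if the distribution of
$\bG[U]$, viewed as an ordered $k$-graph, depends only on $|U|$ for finite $U$.
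It is a \emph{$j$-model} if, in addition, $\bG[U]$ and $\bG^U$ are independent
for every finite $U$. Its \emph{density} is the probability that a given $k$-set
is an edge. It is a \emph{$j$-model for $\cP$} if almost surely all of its finite
induced subgraphs lie in $\cP$.
\end{definition}

A $j$-model is also an $i$-model for every $i\le j$. In a $(k-1)$-model, all
edges are independent.

\begin{thm}\label{thm:dich}
Let $\cP$ be a hereditary class and let $I\subseteq[0,1]$ be a closed interval.
If $\cP$ has no $j$-model with density in $I$, then every large $N$-vertex member
of $\cP$ has a set of $\Omega(L_j(N))$ vertices whose density lies outside $I$.
\end{thm}

The next lemma is the matching construction.

\begin{lemma}\label{lem:lower}
Suppose that $\cP$ has a $j$-model of density $p$, and let $\eta>0$. There is $C$
such that, for all large $N$, some $N$-vertex member of $\cP$ has the property
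that every set of at least $C(\log N)^{1/j}$ vertices has density within $\eta$
of $p$.
\end{lemma}

The point is that $(\log N)^{1/j}=L_{j+1}(N)$, so the lemma at level $j$ meets
the theorem at level $j+1$. Two further statements identify the thresholds.

\begin{prop}\label{prop:pi}
The number $\pi_j(\cH)$ is the supremum of the densities of $\cH$-free
$j$-models.
\end{prop}

\begin{prop}\label{prop:cons}
If some member of $\cH$ is $j$-consistent, then every $\cH$-free $j$-model has
density $0$. Otherwise, there is an $\cH$-free $j$-model with density in
$[c_k,1)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cP$ be the class of $\cH$-free $k$-graphs. If $\alpha<\pi_j(\cH)$, then
$\cP$ has a $j$-model of density greater than $\alpha$, by
Proposition~\ref{prop:pi}. Lemma~\ref{lem:lower} then gives
$r(\cH;t,\alpha)\ge2^{\Omega(t^j)}$. The bound $r(\cH;t,\alpha)\ge t$ is trivial.

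If $\alpha>\pi_j(\cH)$, then $\cP$ has no $j$-model with density in $[\alpha,1]$.
By Theorem~\ref{thm:dich}, every large member of $\cP$ has a set of
$\Omega(L_j(N))$ vertices with density less than $\alpha$. By averaging, such a
set has a subset of any given size $t\ge k$ up to its own with density less than
$\alpha$. So $r(\cH;t,\alpha)$ is $O(t)$ if $j=1$, and is at most
$2^{O(t^{j-1})}$ if $j\ge2$. Combining the bounds at consecutive levels proves
the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EH}]
Let $\cH$ be the family of $k$-graphs with $s$ vertices and $e$ edges. It has a
$j$-consistent member exactly when $e\le g_{k,j}(s)$. By
Propositions~\ref{prop:pi} and \ref{prop:cons}, we have $\pi_j(\cH)=0$ in that
case and $\pi_j(\cH)\ge c_k$ otherwise. The formula now follows from
Theorem~\ref{thm:main}.

It remains to show that $g_{k,j}(s)<g_{k,j+1}(s)$ for $j\le k-2$ and large $s$.
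Take an extremal $j$-consistent $k$-graph $H$ with a suitable order. Color each
$(j+1)$-set by the set of positions that it occupies in the edges containing it,
using one extra color for sets in no edge. By Ramsey's theorem, there is a
monochromatic $k$-set $W$. Distinct $(j+1)$-subsets of one edge have distinct
colors, so every edge meets $W$ in at most $j+1<k$ vertices. Thus $W$ is not an
edge, and adding it to $H$ gives a $(j+1)$-consistent $k$-graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rodl}]
A $(k-1)$-model with density in $(0,1)$ contains every $k$-graph as an induced
subgraph with positive probability. So there is a least $j\le k-1$ for which
$\cP$ has no $j$-model with density in $(0,1)$. Theorem~\ref{thm:dich} with
$I=[\varepsilon,1-\varepsilon]$ gives the lower bound $\Omega(L_j(N))$. The upper
bound is trivial if $j=1$. If $j\ge2$, then $\cP$ has a $(j-1)$-model of some
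density $p\in(0,1)$, and Lemma~\ref{lem:lower} gives the upper bound whenever
$\varepsilon<\min(p,1-p)$.

Finally, the clique on $k+1$ vertices is not $(k-2)$-consistent: in any order,
the edges that omit the first vertex and the last vertex violate the condition.
By Proposition~\ref{prop:cons}, forbidding this clique gives $j=k-1$.
\end{proof}

\subsection{From models to colorings}

We use a standard tail bound for partly dependent sums, due to Janson
\cite{Jan}. For a $k$-set $e$, let $1_e$ indicate that $e$ is an edge.

\begin{lemma}\label{lem:conc}
Consider a $j$-model of density $p$, a set $T$ of $n\ge k$ vertices, and weights
$w_e\in[0,1]$ on the $k$-subsets of $T$. For every $\eta>0$,
\[
\Pr\left[\Big|\sum_e w_e(1_e-p)\Big|\ge\eta\binom nk\right]
\le2\exp\left(-\frac{2\eta^2n^{j+1}}{(2k)^k}\right).
\]
\end{lemma}

\begin{proof}
Each $k$-subset of $T$ meets fewer than $D=2^kn^{k-j-1}$ others in more than $j$
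vertices. So the $k$-subsets can be split greedily into $D$ classes, in each of
which all pairwise intersections have size at most $j$. Within a class, each
indicator is independent of all the others, so the indicators are mutually
independent. Write the sum as $Z=Z_1+\dots+Z_D$, according to the classes.
H\"older's inequality and Hoeffding's lemma give
\[
\E e^{\theta Z}\le\prod_{i=1}^D\big(\E e^{D\theta Z_i}\big)^{1/D}
\le\exp\left(\frac{D\theta^2}8\binom nk\right).
\]
Apply Markov's inequality with $\theta=\pm4\eta/D$, and use
$\binom nk\ge(n/k)^k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Restrict the model to $[N]$, and put $n=\lceil C(\log N)^{1/j}\rceil$. If $C$ is
large, Lemma~\ref{lem:conc} and a union bound over at most $N^n$ sets show that,
with positive probability, every $n$-set has density within $\eta$ of $p$. By
averaging, so does every larger set.
\end{proof}

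\section{Blowing up a cylinder}\label{sec:box}

Mubayi's theorem \cite{Mub} finds a box with sides of order $L_j(N)$ inside a
dense $j$-cylinder. We need a box on which, in addition, a given function of
\emph{all} the coordinates has nearly the same average as on the cylinder. As in
\cite{Mub}, we first count lists of vertices, allowing repetitions. An
exponential weight provides the extra control.

\begin{lemma}\label{lem:box}
For $1\le j\le M$ and $\delta,\eta\in(0,1]$, there is $c>0$ such that the
following holds for large $N$. Let $V_1,\dots,V_M$ be sets of size $N$, let
$Q\subseteq\prod V_i$ be a $j$-cylinder with $|Q|\ge\delta N^M$, and let
$f:\prod V_i\to[0,1]$ have average $\bar f$ on $Q$. Then there are sets
$X_i\subseteq V_i$ of a common size $n\ge cL_j(N)$ such that
$\prod X_i\subseteq Q$ and $f$ has average at least $\bar f-\eta$ on $\prod X_i$.
\end{lemma}

\begin{proof}
If $j=1$, then $Q$ is a product of sets of size at least $\delta N$. Choose a
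random subset of size $\lceil\delta N\rceil$ from each. The expected average of
$f$ is $\bar f$, so some choice works.

Now let $j\ge2$, write $Q=\bigcap_SQ_S$, and set
\[
b=\binom Mj,\qquad\lambda=\frac{b+1}{\delta\eta},\qquad
n=\left\lfloor\Big(\frac{\ln N}{8\lambda}\Big)^{1/(j-1)}\right\rfloor,\qquad
\phi=1_Q\cdot(f-\bar f+\eta).
\]
Then $\phi\le2$, and the average of $\phi$ on $\prod V_i$ is at least
$\delta\eta$.

An \emph{array} $X$ consists of $M$ rows, the $i$th being a list
$(x_{i,1},\dots,x_{i,n})\in V_i^n$. It has $n^M$ \emph{transversals}, obtained by
choosing one entry from each row. For $g:\prod V_i\to[0,\infty)$, let $W_g(X)$ be
the product of $g$ over all transversals. Expectations are over a uniformly
random array. When $\E W_g>0$, let $\nu_g$ be the probability measure on arrays
proportional to $W_g$. Once all rows but the $i$th are fixed, we have
\begin{equation}\label{eq:psi}
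W_g(X)=\prod_{u=1}^n\psi(x_{i,u})
\end{equation}
for a function $\psi$ depending on the fixed rows. So under $\nu_g$, the entries
of any row are independent and identically distributed given the other rows.

\medskip\noindent\emph{Claim.} If $\E W_g>0$ and $|S|=j$, then there is $R$,
equal to $Q_S$ or to its complement, such that
$\E W_{g1_R}\ge2^{-n^j}\E W_g$.

\medskip
We may assume $S=[j]$. Choose $R$ so that it contains
$(x_{1,1},\dots,x_{M,1})$ with $\nu_g$-probability at least $1/2$. For
$0\le i\le j$, let $E_i$ be the event that $R$ contains every transversal using
the first entry of each of the rows $i+1,\dots,M$. For $i\ge1$, given the rows
other than the $i$th, $E_i$ is the intersection of $n$ independent and equally
likely events, one of which is $E_{i-1}$. By Jensen's inequality,
$\nu_g(E_i)\ge\nu_g(E_{i-1})^n$. Hence $\nu_g(E_j)\ge2^{-n^j}$. Membership in $R$
depends only on the first $j$ coordinates, so $\nu_g(E_j)=\E W_{g1_R}/\E W_g$.
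This proves the claim.

\medskip
Let $\Phi(X)$ be the average of $\phi$ over the transversals of $X$, and put
$g_0=\exp(\lambda n^{j-M}\phi)$. Then $W_{g_0}=\exp(\lambda n^j\Phi)$, and
Jensen's inequality gives $\E W_{g_0}\ge e^{(b+1)n^j}$. Applying the claim once
for each $S$, we obtain $g=g_0\prod_S1_{R_S}$, where each $R_S$ is $Q_S$ or its
complement, with
\[
\E W_g\ge2^{-bn^j}e^{(b+1)n^j}\ge e.
\]

Suppose that $W_g(X)>1$. Then all transversals of $X$ lie in every $R_S$, and
$\Phi(X)>0$. The second fact puts some transversal in $Q$, which forces
$R_S=Q_S$ for all $S$. So all transversals lie in $Q$, and the average of $f$
over them exceeds $\bar f-\eta$. Since $\nu_g(W_g\le1)\le1/\E W_g\le1/e$, it
suffices to show that with $\nu_g$-probability at least $1/2$, no row has a
repeated entry.

Fix a row $i$. Each of its entries lies in $n^{M-1}$ transversals, so the
function in \eqref{eq:psi} satisfies $\psi\le\exp(2\lambda n^{j-1})\le N^{1/4}$.
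Put $Z=\sum_{v\in V_i}\psi(v)$. Since $\E W_g\ge1$,
\[
\nu_g(Z\le\sqrt N)\le\E\big[(Z/N)^n1_{Z\le\sqrt N}\big]\le N^{-1/2}.
\]
When $Z>\sqrt N$, two given entries of the row coincide with conditional
probability $\sum_v(\psi(v)/Z)^2\le N^{-1/4}$. So a repeated entry has
probability at most $M(N^{-1/2}+n^2N^{-1/4})$, which is less than $1/2$ for large
$N$.
\end{proof}

\section{Constructing models}\label{sec:models}

We now show that every $k$-graph looks approximately like a $j$-model on some
dense $j$-cylinder. Write $\Ent$ for entropy and $\MI$ for mutual information,
both in bits. A random $k$-graph $\bG$ on a finite set is
\emph{$(j,\eta)$-independent} if $\MI(\bG[U];\bG^U)\le\eta$ for every $U$. This
property passes to induced subgraphs.

Given disjoint nonempty vertex sets $V_1,\dots,V_M$ in a $k$-graph $G$ and a
tuple $x\in\prod V_i$, let $G_x$ be the $k$-graph on $[M]$ in which $e$ is an
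edge when $\{x_i:i\in e\}$ is an edge of $G$. The next lemma is an entropy
regularity argument in the style of Tao \cite{Tao}.

\begin{lemma}\label{lem:reg}
For $M\ge k$ and $\eta>0$, there is $\delta>0$ such that the following holds for
all $G,V_1,\dots,V_M$. There is a $j$-cylinder $Q\subseteq\prod V_i$ with
$|Q|\ge\delta\prod|V_i|$ such that, for uniformly random $x\in Q$, the $k$-graph
$G_x$ is $(j,\eta)$-independent.
\end{lemma}

\begin{proof}
Let $x$ be uniform in $\prod V_i$. A \emph{$q$-coloring} $\kappa$ assigns to each
$S\in\binom{[M]}j$ a function $\kappa_S$ of the coordinates in $S$ that takes at
most $q$ values. We regard $\kappa$ as the random list of all the
$\kappa_S(x)$, and write $\kappa|_U$ for the sublist with $S\subseteq U$. Define
\[
\Psi(\kappa)=\sum_{U\subseteq[M]}\Ent\big(G_x[U]\bigm|\kappa|_U\big),
\]
and let $\Psi_q$ be its minimum over $q$-colorings. The sequence $\Psi_q$ is
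nonincreasing and lies in $[0,2^M\binom Mk]$. Put $\theta=\eta/2^{M+1}$ and
$q'=2^{\binom Mk}q^{\binom Mj}$. Iterating $q\mapsto q'$ from $q=1$, we find $q$,
bounded in terms of $M$ and $\eta$, with $\Psi_{q'}\ge\Psi_q-\theta$. Let
$\kappa$ attain $\Psi_q$.

We claim that for every $U$,
\begin{equation}\label{eq:mi}
\MI\big(G_x[U];G_x^U\bigm|\kappa\big)\le\theta.
\end{equation}
This is trivial if $|U|<k$. Otherwise, fix values $y$ for the coordinates outside
$U$. Each $\kappa_S$, and the indicator of each possible edge of $G_x^U$, now
depends on at most $j$ coordinates in $U$. Assign it to a $j$-subset of $U$
containing those coordinates, assigning $\kappa_S$ to $S$ itself when
$S\subseteq U$. For $S\subseteq U$, let $\kappa^y_S$ be the list of functions
assigned to $S$. For all other $S$, let $\kappa_S^y$ be the original function
$\kappa_S$.

Then $\kappa^y$ is a $q'$-coloring that refines $\kappa$. No term of $\Psi$
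increases under refinement, and the total decreases by at most $\theta$, so the
term for $U$ decreases by at most $\theta$. Given $y$, the list $\kappa^y|_U$
carries the same information as $(\kappa,G_x^U)$. The coordinates inside and
outside $U$ are independent, so averaging over $y$ gives
\[
\Ent\big(G_x[U]\bigm|\kappa,G_x^U\big)
\ge\E_y\Ent\big(G_x[U]\bigm|\kappa^y|_U\big)
\ge\Ent\big(G_x[U]\bigm|\kappa|_U\big)-\theta
\ge\Ent\big(G_x[U]\bigm|\kappa\big)-\theta.
\]
This proves \eqref{eq:mi}.

The values of $\kappa$ divide $\prod V_i$ into at most $q^{\binom Mj}$ cells,
each of which is a $j$-cylinder. Sum \eqref{eq:mi} over $U$ and apply Markov's
inequality. The cells on which $G_x$ is $(j,\eta)$-independent cover at least
half of $\prod V_i$, so one of them covers a fraction at least
$\frac12q^{-\binom Mj}$.
\end{proof}

Approximate models of every size yield an exact one.

\begin{lemma}\label{lem:limit}
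Let $\cP$ be hereditary and let $I$ be a closed interval. Suppose that for every
$m\ge k$ there is a $(j,1/m)$-independent random $k$-graph on $[m]$, taking
values in $\cP$, all of whose edge probabilities are within $1/m$ of $I$. Then
$\cP$ has a $j$-model with density in $I$.
\end{lemma}

\begin{proof}
Fix $\ell$. For each $u\le\ell$, divide the probability distributions on
$k$-graphs with vertex set $[u]$ into finitely many classes of diameter at most
$1/\ell$ in total variation. Take $m\ge\ell$ large, and color each subset of
$[m]$ of size at most $\ell$ by the class of the ordered random $k$-graph that it
induces. By Ramsey's theorem, there is an $\ell$-set on which the color of a
subset depends only on its size. Relabel this set as $[\ell]$, preserving order,
and let $\bG_\ell$ be the random $k$-graph on it.

Pass to a subsequence along which the distribution of $\bG_\ell[\{1,\dots,u\}]$
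converges for every $u$. The limits are compatible, so they define a random
$k$-graph $\bG$ on $\NN$, which is spreadable by construction. Its finite induced
subgraphs lie in $\cP$ almost surely, and its edge probability lies in $I$.
Mutual information is continuous for distributions on a fixed finite set, so
$\bG[U]$ is independent of every finite part of $\bG^U$, and hence of $\bG^U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Write $I=[\alpha,\beta]$. Since $\cP$ has no $j$-model with density in $I$, the
hypothesis of Lemma~\ref{lem:limit} fails for some $m\ge k$. Put $h=2k^2m$.
Choose $M$ so that every three-coloring of the $k$-subsets of $[M]$ has a
monochromatic $h$-set.

Let $G\in\cP$ have $N$ vertices, and take disjoint sets $V_1,\dots,V_M$ of size
$\lfloor N/M\rfloor$. Let $Q$ be given by Lemma~\ref{lem:reg} with $\eta=1/m$.
For $e\in\binom{[M]}k$, let $p_e$ be the probability that $e\in G_x$ for uniform
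$x\in Q$. Color $e$ according to whether
\[
p_e<\alpha-1/m,\qquad p_e>\beta+1/m,\qquad\text{or neither},
\]
and let $A$ be a monochromatic $h$-set. Its color is not the third one, since
otherwise restricting $G_x$ to $m$ elements of $A$ would contradict the choice of
$m$.

Suppose that $A$ has the first color. Let $f(x)$ be the fraction of $k$-subsets
of $A$ that are not edges of $G_x$. Apply Lemma~\ref{lem:box} to $Q$ and $f$ with
$\eta=1/(2m)$, and put $X=\bigcup_{i\in A}X_i$. Then $|X|=\Omega(L_j(N))$. Among
the $k$-subsets of $X$ that meet each $X_i$ at most once, the fraction that are
edges is at most $\alpha-1/(2m)$. The remaining $k$-subsets make up a fraction at
most $\binom k2/h\le1/(4m)$ of the total. So $X$ has density less than $\alpha$.

If $A$ has the second color, the same argument with $1-f$ in place of $f$ gives
a set of density greater than $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pi}]
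First take an $\cH$-free $j$-model of density $p$, restrict it to $[N]$, and let
$\eta>0$. For a $j$-cylinder $Q\subseteq[N]^k$, let $w_e$ be the fraction of the
$k!$ orderings of $e$ that lie in $Q$. Exactly $k!\sum_ew_e1_e$ tuples of $Q$
form edges, and $|Q|\le k!\sum_ew_e+k^2N^{k-1}$. There are only $2^{O(N^j)}$
cylinders. So by Lemma~\ref{lem:conc} and a union bound, the restriction is
$(p,2\eta,j)$-dense with positive probability once $N$ is large. Hence
$\pi_j(\cH)\ge p$.

Conversely, let $0\le d<\pi_j(\cH)$ and $m\ge k$. Let $\delta$ be given by
Lemma~\ref{lem:reg} for $M=m$ and $\eta=1/m$. Take a large $\cH$-free
$(d,\eta',j)$-dense $k$-graph $G$ on an $N$-set $V$, where
$\eta'=\delta/(m(2m)^k)$. Choose disjoint sets $V_1,\dots,V_m$ of size
$\lfloor N/m\rfloor$, and let $Q$ be the cylinder from Lemma~\ref{lem:reg}. For
$e\in\binom{[m]}k$, fixing the coordinates outside $e$ turns $Q$ into a
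$j$-cylinder in $V^k$. Summing the density condition over these coordinates, we
obtain
\[
\Pr_{x\in Q}[e\in G_x]\ge d-\frac{\eta'N^k}{\delta\lfloor N/m\rfloor^k}
\ge d-\frac1m.
\]
Lemma~\ref{lem:limit} with $I=[d,1]$ now gives an $\cH$-free $j$-model of density
at least $d$. When $\pi_j(\cH)=0$, the empty $k$-graph serves as the model.
\end{proof}

\section{Consistent hypergraphs}\label{sec:consistent}

It remains to prove Proposition~\ref{prop:cons}. The main task is to show that a
$j$-model of positive density contains every $j$-consistent $k$-graph.

We use a representation theorem. Let $F:[0,1]^{2^{[k]}}\to\{0,1\}$ be
measurable, and let $W$ be an ordered set. Take independent uniform variables
$\xi_S\in[0,1]$ for all $S\subseteq W$ with $|S|\le k$, including
$S=\emptyset$. Define $\bG_F(W)$ by making $\{v_1<\dots<v_k\}$ an edge when
\[
F\big((\xi_{\{v_i:i\in P\}})_{P\subseteq[k]}\big)=1.
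\]

\begin{thm}[Kallenberg \cite{Kal92}; see also {\cite[Chapter 7]{Kal05}}]
Every spreadable random $k$-graph on $\NN$ has the same distribution as
$\bG_F(\NN)$ for some measurable $F$.
\end{thm}

Fix $F$ representing a $j$-model of density $p$. Call $\xi_S$ \emph{low} if
$|S|\le j$, and \emph{high} otherwise. The function $F$ may depend on the low
variables, but we show that they do not affect the distribution. The proof uses
the iterated Cauchy--Schwarz doubling familiar from hypergraph quasirandomness
(see, e.g., \cite{CHPS}).

\begin{lemma}\label{lem:low}
Let $U$ be a finite ordered set, and let $Y$ be a function of $\bG_F(U)$. The
conditional expectation of $Y$ given the low variables is almost surely
constant.
\end{lemma}

\begin{proof}
We may assume that $|U|\ge k$ and $\E Y=0$. Let $S_1,\dots,S_b$ be the
$j$-subsets of $U$. It suffices to prove that $\E[Yg_1\cdots g_b]=0$ whenever
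each $g_i$ is a function of $(\xi_T)_{T\subseteq S_i}$ with $|g_i|\le1$, since
such products span a dense subspace of the square-integrable functions of the
low variables.

We build ordered sets $U_0=U,U_1,\dots,U_b$. Each $U_i$ has a projection to $U$
and a family $\mathcal C_i$ of $2^i$ \emph{copies} of $U$, that is, subsets which
project order-isomorphically onto $U$. Start with $\mathcal C_0=\{U\}$. To form
$U_i$ from $U_{i-1}$, keep the vertices that project into $S_i$, and replace
every other vertex $v$ by two consecutive vertices $v^0<v^1$. Each copy in
$\mathcal C_{i-1}$ gives two copies in $\mathcal C_i$, one using the vertices
$v^0$ and one using the vertices $v^1$.

Write $Y(C)$ and $g_l(C)$ for $Y$ and $g_l$ evaluated on the variables of a copy
$C$, and put
\[
a_i=\E\prod_{C\in\mathcal C_i}\Big(Y(C)\prod_{l>i}g_l(C)\Big).
\]
In $a_{i-1}$, condition on those $\xi_T$ for which $T$ projects into $S_i$. The
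factors $g_i(C)$ become constants of absolute value at most $1$. The
Cauchy--Schwarz inequality removes them and produces two conditionally
independent copies of the remaining product. This gives $a_{i-1}^2\le a_i$.

Two distinct copies in $\mathcal C_b$ were separated at some step $i$, so their
common vertices project into $S_i$. Hence they share at most $j$ vertices. By the
definition of a $j$-model, each $Y(C)$ is independent of the product of the
others. Therefore $a_b=0$, and so $a_0=0$.
\end{proof}

This lets us separate the different positions that a vertex occupies.

\begin{lemma}\label{lem:embed}
Let $H$ be a $j$-consistent $k$-graph on an $s$-set $V$, ordered as in the
definition. Then $\Pr[H\subseteq\bG_F(V)]\ge p^{s^k}$.
\end{lemma}

\begin{proof}
Order $V^*=[k]\times V$ lexicographically. For an edge $e=\{v_1<\dots<v_k\}$ of
$H$, put $e^*=\{(1,v_1),\dots,(k,v_k)\}$. Let $Y$ indicate that every $e^*$ is an
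edge of $\bG_F(V^*)$.

We first bound $\E Y$. Given the variables $\xi_T$ with $T$ disjoint from the
part $\{i\}\times V$, the families of variables attached to the individual
vertices of that part are independent and identically distributed. Applying
Jensen's inequality to each part in turn, as in the claim in
Lemma~\ref{lem:box}, we find that all $s^k$ transversals of the $k$ parts are
edges with probability at least $p^{s^k}$. Hence $\E Y\ge p^{s^k}$.

Let $\mathcal T$ be the family of all subsets of the sets $e^*$, and let $\bar T$
denote the projection of $T\in\mathcal T$ to $V$. Since $H$ is $j$-consistent,
$T\mapsto\bar T$ is injective on the members of $\mathcal T$ of size greater than
$j$.

Let $(\xi_S)_{S\subseteq V}$ be the variables defining $\bG_F(V)$. For $m\ge1$,
define variables $(\xi^m_T)_{T\in\mathcal T}$ as follows. If $|T|>j$, put
$\xi_T^m=\xi_{\bar T}$. If $|T|\le j$, choose $\xi_T^m$ uniformly from the dyadic
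interval of length $2^{-m}$ containing $\xi_{\bar T}$, making these choices
independently. By injectivity, the high variables $\xi_T^m$ are independent and
uniform, and they are independent of the low ones. The low variables $\xi_T^m$
have an absolutely continuous joint distribution. So Lemma~\ref{lem:low} gives
\[
\E\,Y(\xi^m)=\E Y\ge p^{s^k}\qquad\text{for every }m.
\]

For a single edge $e$, both $(\xi^m_T)_{T\subseteq e^*}$ and
$(\xi_{\bar T})_{T\subseteq e^*}$ are uniform on $[0,1]^{2^{[k]}}$, and they
differ by at most $2^{-m}$ in each coordinate. Approximating $F$ in $L^1$ by
continuous functions, we see that the values of $F$ at these two points agree
with probability tending to $1$. Thus $Y(\xi^m)$ converges in $L^1$ to the
indicator of $H\subseteq\bG_F(V)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cons}]
The first statement follows from Lemma~\ref{lem:embed}. For the second, suppose
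that no member of $\cH$ is $j$-consistent, so that $j\le k-2$. We use the
position-labelling construction of \cite{RRSvan,MR}. Independently label each
$S\subseteq\NN$ with $j<|S|<k$ by a uniformly random $|S|$-subset of $[k]$. Make
$e$ an edge when every such $S\subseteq e$ is labelled by the set of positions
that it occupies in $e$.

Every finite subgraph is $j$-consistent in the natural order, so this random
$k$-graph is $\cH$-free. It is clearly spreadable. The subgraph on $U$ depends
only on the labels of subsets of $U$ of size greater than $j$, and a $k$-set
meeting $U$ in at most $j$ vertices contains no such subset. So we have a
$j$-model, and its density is $\prod_{j<i<k}\binom ki^{-\binom ki}\in[c_k,1)$.
\end{proof}

\section{Concluding Remarks}

We have not settled the original problem, in which $\alpha=0$. Our lower bounds
apply to it, giving $r_k(s,e;t)\ge2^{\Omega(t^j)}$ whenever $e>g_{k,j}(s)$. The
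constants in our upper bounds come from compactness, and they say nothing useful
when $\alpha$ tends to $0$ with $t$. What Theorem~\ref{thm:EH} shows is that
these lower bounds are the best obtainable from colorings in which every $t$-set
has red density bounded away from zero.

This bears on the conjecture of Ascoli, He, and Yu \cite{AHY} that
$r_3(s,g_3(s)+1;t)\ge2^{\Omega(t)}$. It would follow from the next statement,
which is also necessary for any proof by colorings of that kind.

\begin{conj}
For every $s$, we have $g_{3,1}(s)=g_3(s)$.
\end{conj}

Iterated blowups are $1$-consistent, so $g_{3,1}(s)\ge g_3(s)$. In the other
direction, orient the pairs in positions $\{1,2\}$ and $\{2,3\}$ forwards and the
pairs in positions $\{1,3\}$ backwards. Every edge of a $1$-consistent $3$-graph
becomes a cyclic triangle. The bound on cyclic triangles used in
\cite{CFS10,AHY} then proves the conjecture when $s$ is a power of $3$, or a sum
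or difference of two such powers.

The later thresholds in Theorem~\ref{thm:EH} are defined by finite problems, but
we do not have a formula for them.

\begin{problem}
Determine $g_{k,j}(s)$, at least asymptotically in $s$, for $2\le j\le k-2$.
\end{problem}

Finally, Theorem~\ref{thm:main} omits at most $k-2$ positive values of $\alpha$,
and it would be interesting to know whether new growth rates appear there.

\begin{problem}
Determine the growth of $r(\cH;t,\alpha)$ when $\alpha=\pi_j(\cH)>0$.
\end{problem}

\end{document}
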